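\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\fq}[1]{\mathbb{F}_{q^{#1}}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_q}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Hb}{\overline{H}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rank}{rank}
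\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\soc}{soc}

\title{The Morava $E$-theory of general linear groups\\ over arbitrary finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E$ be Morava $E$-theory of any height $n\geq 1$ at any prime $p$. We show that
$\bigoplus_d E^*(BGL_d(\Fq))$ is a polynomial ring under the transfer product if and only if $p$ does not divide
$q$. When $p\nmid q$ we give explicit generators and extend Marsh's structure theorem for $GL_p$ to all
dimensions, with no further condition on $p$ or $q$. When $p\mid q$, $n\geq 4$ and $d$ is large, we show that
$BGL_d(\Fq)$ has torsion in its $E$-theory and classes of odd degree in its Morava $K$-theory. The proof
produces, at every prime including $2$, a finite $p$-group whose Morava $K$-theory has classes of odd degree at
all heights $n\geq 2$.
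\end{abstract}

\section{Introduction}

\subsection{Background}

Fix a prime $p$ and an integer $n\geq 1$, and let $E$ be the Morava $E$-theory with
$E^*=\Z_p[[u_1,\ldots,u_{n-1}]][u^{\pm1}]$. For a finite group $G$, the character theory of Hopkins, Kuhn and
Ravenel (\cite{HKR}) describes $E^*(BG)$ once $p$ has been inverted. We are concerned with the integral
structure when $G=GL_d(\Fq)$.

For $q$ prime to $p$, Tanabe (\cite{Tanabe}) presented $K(n)^*(BGL_d(\Fq))$ as a ring of Galois coinvariants.
The relations are hard to unravel, and do not exhibit a basis. Marsh (\cite{Marsh}) lifted the presentation to
$E$-theory and analysed the dimensions $d\leq p$ for $p$ odd and $q=1$ mod $p$. His main theorem describes
$E^0(BGL_p(\Fq))$ by two jointly injective surjections $\alpha$ and $\beta$. These give a rational splitting,
their kernels are summands and are each other's annihilators, and $\ker(\beta)$ is principal.

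The strongest later result known to us is due to Hutchinson, Marsh and Strickland (\cite{HMS}). Still for $p$ odd
and $q=1$ mod $p$, they proved that $\bigoplus_dE^0(BGL_d(\Fq))$ is polynomial under the transfer product, and
identified the generators, indecomposables, primitives and socles. Their proof goes through a complete
calculation of the Atiyah-Hirzebruch spectral sequence. They remark that other $q$ prime to $p$ should be
accessible through a Galois extension, that they have not checked the prime $2$ (where they suggest $q=1$ mod $4$
may be needed), and that characteristic $p$ is a much harder problem.

All of this rests on $K(n)^*(BG)$ lying in even degrees. Ravenel conjectured that this holds for every finite
group. Kriz (\cite{Kriz}) disproved the conjecture at $p=3$, and Kriz and Lee (\cite{KrizLee}) at all odd primes,
using the Sylow $p$-subgroup of $GL_4(\Fp)$. This does not decide the question for the general linear groups
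themselves. At $p=2$ many groups are known to satisfy the conjecture (see, for example, \cite{Schuster32}), and
we know of no earlier counterexample.

\subsection{Outline}

Section 2 gathers known results on freeness, characters and duality. In Section 3 we take $q$ prime to $p$ and
prove an exponential formula, which expresses certain integrals over $GL_d(\Fq)$ in terms of integrals over the
cyclic groups $\fq{k}^\times$.

In Section 4 we use that formula to show that $\bigoplus_dE^0(BGL_d(\Fq))$ is polynomial on explicit powers of
Euler classes, for every $p$ and every $q$ prime to $p$ (Theorem \ref{thm:poly}). No spectral sequence is needed.
We deduce the analogue of Marsh's theorem in every dimension (Theorem \ref{thm:structure}). For $p$ odd and $q=1$
mod $p$ this gives a new proof of the results of \cite{HMS} just described. The other cases include $p=2$ with
$q=3$ mod $4$, where the rings of indecomposables need not be domains.

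In Section 5 we take $q$ to be a power of $p$. We construct a $p$-group of nilpotency class two with
$K(n)^{\mathrm{odd}}\neq0$ for all $n\geq2$ (Theorem \ref{thm:pgroup}); in particular, Ravenel's conjecture fails
at the prime $2$. We then show that $E^0(BGL_d(\Fq))$ has $p$-torsion for $n\geq4$ and all large $d$, and that
polynomiality fails at every height (Theorem \ref{thm:charp}). Thus, for all $p$, $n$ and $q$,
$$\bigoplus_{d\geq 0}E^*(BGL_d(\Fq))\text{ is polynomial over }E^*\iff p\nmid q.$$
We do not decide whether $E^0(BGL_d(\Fq))$ can have torsion at heights $2$ and $3$.

\subsection{Notational conventions}

\begin{itemize}
\item We write $\mm$ for the maximal ideal of $E^0$, $K$ for the $2$-periodic Morava $K$-theory with $K^0=\Fp$,
and $L$ for an algebraic closure of the fraction field of $E^0$. The rank of an $E^0$-module $M$ is
$\dim_L(L\otimes_{E^0}M)$.
\item We write $[j](x)$ for the $j$-series of the formal group law of $E$. For $f\in E^0[[x]]$ we let $\ord(f)$
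be the order of vanishing at $x=0$ of $f$ mod $\mm$. Thus $\ord([j](x))=p^{nv_p(j)}$, where $v_p$ is the $p$-adic
valuation.
\item We put $G_d=GL_d(\Fq)$, $R_d=E^0(BG_d)$ and $R=\bigoplus_{d\geq0}R_d$. The \emph{transfer product}
$a\times b=\tr_{G_i\times G_j}^{G_{i+j}}(a\otimes b)$ makes $R$ a commutative graded $E^0$-algebra.
Juxtaposition and powers refer to the cup product. Generators of a graded polynomial ring are taken to be
homogeneous.
\item Ordinary cohomology has coefficients in $\Fp$ unless others are shown, and $Q_0,Q_1$ are the first two
Milnor operations.
\end{itemize}

\section{Preliminaries}

\subsection{Free modules and even groups}

\begin{lem}\label{lem:summand}
Let $F$ be a finitely generated free $E^0$-module. Elements of $F$ which are linearly independent mod $\mm$ form a
basis of a summand. If $A\subseteq B\subseteq F$, where $A$ is a summand of $F$ and $\rank(B)\leq\rank(A)$, then
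$A=B$.
\end{lem}
\begin{proof}
The first claim follows from Nakayama's lemma. For the second, $B/A$ is a torsion submodule of the free module
$F/A$.
\end{proof}

Call a finite group $G$ \emph{even} if $K(n)^*(BG)$ is concentrated in even degrees. The following is contained in
\cite[Corollary 4.4]{GS} and \cite[Section 3]{Str98}.

\begin{prop}\label{prop:even}
For a finite group $G$, the $E^*$-module $E^*(BG)$ is finitely generated. It is free on generators of even degree
if and only if $G$ is even, and in that case $K^0(BG)=E^0(BG)/\mm$.
\end{prop}

Even groups satisfy the K\"unneth isomorphism, so products of even groups are even. We include a proof of the next
result to make clear that it covers $p=2$.

\begin{lem}\label{lem:GLeven}
If $p\nmid q$ then $G_d$ is even.
\end{lem}
\begin{proof}
By the transfer it is enough to treat a Sylow $p$-subgroup. By \cite{Weir} and \cite{CarterFong}, this is a product
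of groups obtained from cyclic or semidihedral groups by repeatedly forming wreath products with $C_p$. Cyclic
groups are even. So are semidihedral groups, by \cite{Schuster} for $n>1$ and \cite{Atiyah} for $n=1$.

It remains to recall why wreath products preserve evenness (compare \cite{Hunton}). The spectrum $E$ is an
$E_\infty$ ring (\cite{GH}). If $H$ is even then the $E$-module $E^{BH}$ is a finite sum of copies of $E$. Its
$p^{\text{th}}$ tensor power $E^{BH^p}$ is therefore, $C_p$-equivariantly, a sum of copies of $E$ and $E[C_p]$.
Taking homotopy fixed points shows that $E^{B(C_p\ltimes H^p)}$ is a sum of copies of $E^{BC_p}$ and $E$.
\end{proof}

\subsection{Characters and duality}

Write $\Rep(G)$ for the set of conjugacy classes of homomorphisms $\rho:\Z_p^n\to G$, and $Z_G(\rho)$ for the
centraliser of the image of $\rho$. We use Theorems A, C and D of \cite{HKR} in the following form.

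\begin{prop}\label{prop:HKR}
Let $G$ be a finite group.
\begin{enumerate}
\item In any complex oriented theory, a class on $BG$ which restricts to zero on every abelian subgroup is killed
by a power of $|G|$.
\item There is a natural isomorphism of $L$-algebras $L\otimes_{E^0}E^0(BG)\simeq\Map(\Rep(G),L)$, and
$L\otimes_{E^0}E^1(BG)=0$. We write $a(\rho)$ for the value of $a$ at $\rho$.
\item For $H\leqslant G$ we have $\tr_H^G(a)(\rho)=\sum a(g^{-1}\rho g)$, summed over the cosets $gH$ fixed by
$\rho$.
\end{enumerate}
\end{prop}

In particular, a finite $G$-set gives a class in $E^0(BG)$ whose value at $\rho$ is the number of points fixed by
$\rho$. If $G$ is even then a class in $E^0(BG)$ is determined by its values.

\begin{prop}[Strickland]\label{prop:duality}
Let $G$ be even. Then
$$\int_Ga=\sum_{\rho\in\Rep(G)}\frac{a(\rho)}{|Z_G(\rho)|}$$
lies in $E^0$ for all $a\in E^0(BG)$, and the pairing $(a,b)\mapsto\int_Gab$ on $E^0(BG)$ is perfect. If
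$H\leqslant G$ is also even then $\int_G\tr_H^G(a)\,b=\int_Ha\,\res_H^G(b)$.
\end{prop}
\begin{proof}
The duality theorem of \cite{Str00} says that the transfer of $1$ along the diagonal $G\to G\times G$ is the
copairing of a perfect pairing on $E^0(BG)$. By Proposition \ref{prop:HKR}, its value at $(\rho,\rho')$ is
$|Z_G(\rho)|$ if $\rho$ and $\rho'$ are conjugate, and zero otherwise. The pairing is therefore the one stated.
The last claim follows from part 3 of the same proposition.
\end{proof}

\begin{cor}\label{cor:cyclic}
Let $C$ be a finite cyclic group, so that $E^0(BC)=E^0[[x]]/[\,|C|\,](x)$, and put $M=|\Rep(C)|$. Then $\int_Cf$ is a
unit if $\ord(f)=M-1$, and lies in $\mm$ if $\ord(f)\geq M$.
\end{cor}
\begin{proof}
We have $E^0(BC)/\mm=\Fp[x]/x^M$, which gives the second claim. The pairing stays perfect mod $\mm$, so $\int_C$
cannot vanish on the one-dimensional ideal $(x^{M-1})$.
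\end{proof}

\section{Generalised characters of the general linear groups}

Throughout Sections 3 and 4 we assume that $p\nmid q$.

\subsection{Representation theory}

Let $\Phi=\Hom_{\mathrm{cts}}(\Z_p^n,\Fbar^\times)\simeq(\Z/p^\infty)^n$. By an \emph{orbit} we mean an orbit of
$\phi\mapsto\phi^q$ on $\Phi$. We put
$$\Phi_k=\{\phi\in\Phi\mid\phi^{q^k}=\phi\}=\Rep(\fq{k}^\times).$$
The set $\Rep(G_d)$ consists of the isomorphism classes of $d$-dimensional $\Fq$-representations of $\Z_p^n$, and
these are semisimple by Maschke's theorem. There is one irreducible $V_O$ for each orbit $O$. It has dimension
$|O|$ and endomorphism field $\fq{|O|}$, and splits over $\Fbar$ as $\bigoplus_{\phi\in O}\phi$. The centraliser of
$\bigoplus_OV_O^{m_O}$ is thus $\prod_OGL_{m_O}(\fq{|O|})$.

\begin{defn}
Let $1=d_0<d_1<d_2<\cdots$ be the distinct values taken by the multiplicative order of $q$ mod $p^j$, for
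$j\geq0$. With the convention $M_{-1}=0$, put
$$w_i=v_p(q^{d_i}-1),\qquad M_i=|\Phi_{d_i}|=p^{nw_i},\qquad r_i=(M_i-M_{i-1})/d_i.$$
\end{defn}

For example, if $p$ is odd and $v_p(q-1)=v>0$ then $d_i=p^i$ and $w_i=v+i$. If $p=2$ and $q=3$ then $d_i=2^i$ and
the $w_i$ are $1,3,4,5,\ldots$.

\begin{lem}\label{lem:orbits}
Every orbit has size $d_i$ for some $i$, and there are $r_i$ orbits of size $d_i$. If $1\leq k<d_i$ then
$\Phi_k\subseteq\Phi_{d_{i-1}}$. Further,
$$\sum_{d\geq 0}\rank(R_d)T^d=\prod_{i\geq0}(1-T^{d_i})^{-r_i}.$$
\end{lem}
\begin{proof}
If $\phi$ has order $p^j$ then the size of its orbit is the order of $q$ mod $p^j$. Each $d_i$ divides the next, so
$\Phi_{d_i}$ is the union of the orbits of size at most $d_i$. This proves the claims about orbits, and the last
formula follows since $\rank(R_d)=|\Rep(G_d)|$.
\end{proof}

\subsection{Chern classes}

Fix an embedding $\Fbar^\times\to S^1$. By the theorem of Friedlander and Mislin (\cite{FM}; see also
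\cite[Chapter 4]{Marsh}), restriction to the diagonal matrices identifies $E^0(BGL_d(\Fbar))$ with
$E^0[[x_1,\ldots,x_d]]^{\Sigma_d}$. So each $f\in E^0[[x]]$ gives classes
$$N_d(f)=\prod_{j=1}^df(x_j),\qquad\tau_d(f)=\sum_{j=1}^df(x_j)$$
in $R_d$. The Euler class is $c_d=N_d(x)$. Note that $N_{i+j}(f)$ restricts to $N_i(f)\otimes N_j(f)$ on
$G_i\times G_j$.

Each $\phi\in\Phi$ gives an $E^0$-algebra map $E^0[[x]]\to L$, written $f\mapsto f(\phi)$. The elements $x(\phi)$
are distinct, and $x(\phi\psi)$ is the formal sum of $x(\phi)$ and $x(\psi)$. If $\rho$ splits over $\Fbar$ as
$\bigoplus_j\phi_j$ then, by naturality, $N_d(f)(\rho)=\prod_jf(\phi_j)$ and $\tau_d(f)(\rho)=\sum_jf(\phi_j)$. We
also write
$$f^{(k)}=\prod_{j=0}^{k-1}f([q^j](x)),\qquad y_k=x^{(k)}=\prod_{j=0}^{k-1}[q^j](x),$$
so that $\ord(y_k)=k$.

\subsection{An exponential formula}

Let $\nu_d\in R_d$ be the class of the set of nilpotent $d\times d$ matrices, on which $G_d$ acts by conjugation.
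Its value at $\rho$ counts the nilpotent endomorphisms of $\rho$. There are $Q^{m(m-1)}$ nilpotent $m\times m$
matrices over $\mathbb{F}_Q$ (\cite{FineHerstein}), so
$$\nu_d\Big(\bigoplus_OV_O^{m_O}\Big)=\prod_Oq^{|O|m_O(m_O-1)}.$$
The next calculation is in the spirit of Kung's cycle index (\cite{Kung}). The weight $\nu_d$ is chosen so that an
identity of Euler applies.

\begin{prop}\label{prop:exp}
Let $\epsilon$ be an indeterminate and let $f\in E^0[[x]][\epsilon]$. Then, in $L[\epsilon][[T]]$,
$$\sum_{d\geq0}T^d\int_{G_d}\nu_dN_d(f)=\exp\Big(\sum_{k\geq1}\frac{T^k}{k}\int_{\fq{k}^\times}f^{(k)}\Big).$$
\end{prop}
\begin{proof}
Put $f(O)=\prod_{\phi\in O}f(\phi)$. The left-hand side is $\prod_Oe_{q^{|O|}}(f(O)T^{|O|})$, where
$$e_Q(z)=\sum_{m\geq0}\frac{Q^{m(m-1)}z^m}{|GL_m(\mathbb{F}_Q)|}
=\sum_{m\geq0}\frac{Q^{m(m-1)/2}z^m}{(Q-1)(Q^2-1)\cdots(Q^m-1)}.$$
Comparing coefficients gives $e_Q(z)=(1-z)e_Q(Qz)$, and hence $\log e_Q(z)=\sum_{j\geq1}z^j/(j(Q^j-1))$. The
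logarithm of the left-hand side is therefore
$$\sum_O\sum_{j\geq1}\frac{f(O)^jT^{j|O|}}{j(q^{j|O|}-1)}.$$
If $k=j|O|$ then each of the $k/j$ elements $\phi\in O$ satisfies $f^{(k)}(\phi)=f(O)^j$. So the coefficient of
$T^k$ is $\sum_{\phi\in\Phi_k}f^{(k)}(\phi)/(k(q^k-1))$, as required.
\end{proof}

Differentiating removes the denominators $k$ and leaves an identity in $E^0$.

\begin{cor}\label{cor:newton}
For $d\geq1$, $m\geq0$ and $g\in E^0[[x]]$ we have
$$\int_{G_d}\nu_dc_d^m\tau_d(g)
=\sum_{k=1}^d\Big(\int_{G_{d-k}}\nu_{d-k}c_{d-k}^m\Big)\Big(\int_{\fq{k}^\times}g\,y_k^m\Big).$$
\end{cor}
\begin{proof}
Take $f=x^m(1+\epsilon g)$ and work mod $\epsilon^2$. Then $N_d(f)=c_d^m(1+\epsilon\tau_d(g))$. The map
$\phi\mapsto\phi^q$ permutes $\Phi_k$ and preserves the values of $y_k$ there, so
$\int f^{(k)}=\int y_k^m+\epsilon k\int g\,y_k^m$, the integrals being over $\fq{k}^\times$. Now compare
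coefficients of $\epsilon T^d$ in Proposition \ref{prop:exp}.
\end{proof}

\section{The ring $E^0(BGL_d(\Fq))$ for $q$ prime to $p$}

\subsection{Polynomial generators}

\begin{theorem}\label{thm:poly}
Let $p$ be any prime and $q$ any prime power not divisible by $p$. Then $E^1(BG_d)=0$ for all $d$, and $R$ is a
polynomial ring over $E^0$ under the transfer product, freely generated by the classes
$$c_{d_i}^m\in E^0(BGL_{d_i}(\Fq))\qquad(i\geq0,\quad0\leq m<r_i).$$
Thus the transfer monomials of total dimension $d$ in these classes form a basis of $E^0(BGL_d(\Fq))$. The same
statements hold with $K$ in place of $E$.
\end{theorem}

We first work with the modified classes $a_{i,m}=\nu_{d_i}c_{d_i}^m$, for $i\geq 0$ and $0\leq m<r_i$.

\begin{prop}\label{prop:independent}
The classes $a_{i,m}$ are algebraically independent over $\Fp$ in $R/\mm R$.
\end{prop}
\begin{proof}
It is enough to consider those with $i\leq I$, for some fixed $I$. Take indeterminates $b_j$ for $0\leq j<M_I$, put
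$f=1+\sum_jb_jx^j$, and define
$$\Psi:R\to E^0[b_0,\ldots,b_{M_I-1}],\qquad\Psi(a)=\int_{G_d}aN_d(f)\quad(a\in R_d).$$
This is an algebra map, since Proposition \ref{prop:duality} gives
$$\Psi(a\times a')=\int_{G_d\times G_{d'}}aN_d(f)\otimes a'N_{d'}(f)=\Psi(a)\Psi(a').$$
The coefficient of $b_j$ in the linear part of $\Psi(a)$ is $\int_{G_d}a\,\tau_d(x^j)$.

Put $j(i,m)=M_i-1-md_i$. Since $m<r_i$ we have $M_{i-1}\leq j(i,m)<M_i$, so these integers are all distinct. Let
$j\geq j(i,m)$ and expand $\int_{G_{d_i}}a_{i,m}\tau_{d_i}(x^j)$ by Corollary \ref{cor:newton}. For $k<d_i$ we have
$$\ord(x^jy_k^m)\geq M_{i-1}\geq|\Phi_k|,$$
so the $k^{\text{th}}$ term lies in $\mm$ by Corollary \ref{cor:cyclic}. The remaining term is the integral over
$\fq{d_i}^\times$ of a series of order $j+md_i$. By the same corollary it is a unit if $j=j(i,m)$, and lies in
$\mm$ if $j>j(i,m)$.

So, mod $\mm$, the last variable to appear in the linear part of $\Psi(a_{i,m})$ is $b_{j(i,m)}$. These linear parts
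are therefore linearly independent over $\Fp$. Polynomials with linearly independent linear parts are
algebraically independent: once their constant terms are subtracted, the lowest homogeneous component of a
relation between them would be a relation between the linear parts. The result follows.
\end{proof}

\begin{cor}\label{cor:dec}
The ring $R$ is polynomial on the $a_{i,m}$. For $d\geq1$, the submodule $\Dec_d=\sum_{0<j<d}R_j\times R_{d-j}$ is
a summand of $R_d$, and consists precisely of the classes which vanish on all irreducible representations.
\end{cor}
\begin{proof}
Consider the map to $R$ from the polynomial ring on the $a_{i,m}$. In each dimension it is a map between free
modules of equal finite rank, by Lemmas \ref{lem:GLeven} and \ref{lem:orbits}. It is injective mod $\mm$, and so is
an isomorphism.

It follows that $\Dec_d$ is a summand whose corank is the number of irreducibles of dimension $d$. Its elements
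vanish on those irreducibles by the transfer formula. The module of all classes vanishing there has at least the
same corank, so Lemma \ref{lem:summand} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
The class $\nu_d$ takes the value $1$ on each irreducible, so $a_{i,m}=c_{d_i}^m$ mod $\Dec_{d_i}$. Hence the
$c_{d_i}^m$ also generate $R$, and by comparing ranks they do so freely. The claims about $E^1$ and $K$ follow from
Proposition \ref{prop:even} and Lemma \ref{lem:GLeven}.
\end{proof}

\subsection{The maps $\alpha$ and $\beta$}

For $d\geq2$, let $\mathcal{S}_d$ be the subring of $\prod_{0<j<d}E^0(B(G_j\times G_{d-j}))$ consisting of the
families $(a_j)$ such that $a_j(\rho)=a_{j'}(\rho')$ whenever $\rho$ and $\rho'$ are conjugate in $G_d$. Restriction
gives a map $\beta:R_d\to\mathcal{S}_d$, whose kernel consists of the classes vanishing on all reducible
representations.

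Now suppose that $d=d_i$ with $i\geq1$. Put $r=r_i$, $\Phi'=\Phi_{d_{i-1}}$, $\Gamma=\Gal(\fq{d}/\Fq)$ and
$$D=E^0[[x]]\big/\big([p^{w_i}](x)/[p^{w_{i-1}}](x)\big).$$
This quotient of $E^0(B\fq{d}^\times)$ is free of rank $dr$. Its defining relation vanishes at the $dr$ points of
$\Phi_d\setminus\Phi'$, so $D$ is the image of $E^0(B\fq{d}^\times)$ in $\Map(\Phi_d\setminus\Phi',L)$. In
particular $\Gamma$ acts on $D$. An embedding $\fq{d}^\times\to G_d$, given by a choice of basis, induces a map
$\alpha:R_d\to D$ with $\alpha(a)(\phi)=a(V_O)$ for $\phi\in O$. Hence $\alpha$ lands in $D^\Gamma$. We write
$y=y_d=\alpha(c_d)$.

\begin{theorem}\label{thm:structure}
Let $p\nmid q$ and $d\geq2$. If $d$ is not one of the $d_i$ then $\beta:R_d\to\mathcal{S}_d$ is an isomorphism. If
$d=d_i$ then the following hold.
\begin{enumerate}
\item The maps $\alpha:R_d\to D^\Gamma$ and $\beta:R_d\to\mathcal{S}_d$ are surjective and jointly injective, and
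$D^\Gamma=E^0[y]/h(y)$ for a monic polynomial $h$ equal to $y^r$ mod $\mm$.
\item The cokernel of $R_d\to D^\Gamma\times\mathcal{S}_d$ is killed by $p^{w_i}$, so this map is a rational
isomorphism.
\item The ideals $\ker(\alpha)=\Dec_d$ and $\ker(\beta)$ are $E^0$-module summands, and each is the annihilator of
the other.
\item The ideal $\ker(\beta)$ is free of rank one over $D^\Gamma$, generated by
$$t=\sum_{j=1}^dx_j^{d-1}[p^{w_{i-1}}](x_j).$$
\item Put $s=r_0+\cdots+r_{i-1}$. In $K^0(BG_d)$, the classes $t$ and $c_d^s$ generate the same ideal, and
$c_d^{s+r-1}$ generates the socle.
\end{enumerate}
\end{theorem}

When $p$ is odd, $q=1$ mod $p$ and $d=p$, every reducible representation is diagonalisable. Our $\beta$ then has the
same kernel as restriction to the maximal torus, which is the map used by Marsh. We prove the theorem in several
steps.

\begin{lem}\label{lem:onto}
For all $d\geq2$ the map $\beta$ is surjective, and its kernel is a summand. If $d=d_i$ then $\alpha$ is
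surjective, $\ker(\alpha)=\Dec_d$, and $D^\Gamma$ is as stated.
\end{lem}
\begin{proof}
By Proposition \ref{prop:duality}, the restriction map $R_d\to\prod_jE^0(B(G_j\times G_{d-j}))$ is the transpose of
the sum of the transfers, whose image $\Dec_d$ is a summand. Its kernel and image are therefore summands, and the
rank of its image is the number of reducible elements of $\Rep(G_d)$. The rank of $\mathcal{S}_d$ is at most this
number, so $\beta$ is surjective by Lemma \ref{lem:summand}.

Corollary \ref{cor:dec} gives $\ker(\alpha)=\Dec_d$. In $D/\mm=\Fp[x]/x^{dr}$ the elements $1,y,\ldots,y^{r-1}$ are
linearly independent and $y^r=0$. Since $D^\Gamma$ has rank at most $r$, Lemma \ref{lem:summand} shows that these
$r$ elements are a basis for it. The remaining claims follow.
\end{proof}

\begin{lem}\label{lem:e}
If $d=d_i$ then there is a class $e\in R_d$ with value $q^d-1$ on each irreducible representation and $0$ on each
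reducible one.
\end{lem}
\begin{proof}
The sum of the values of $a\in R_d$ on the irreducibles is the trace of multiplication by $\alpha(a)$ on
$D^\Gamma$, and so lies in $E^0$. By duality this functional is $a\mapsto\int_{G_d}ea$ for some $e\in R_d$. An
irreducible has centraliser of order $q^d-1$, so $e$ has the stated values.
\end{proof}

\subsection{The kernel of $\beta$}

We continue to assume that $d=d_i$ with $i\geq1$.

\begin{prop}\label{prop:t}
The matrix $\big(\int_{G_d}tc_d^{m+m'}\big)_{0\leq m,m'<r}$ is invertible over $E^0$, and the classes $tc_d^m$ for
$0\leq m<r$ form a basis of $\ker(\beta)$.
\end{prop}
\begin{proof}
We have $t=\tau_d(g)$, where $g=x^{d-1}[p^{w_{i-1}}](x)$ vanishes on $\Phi'$. Every character occurring in a
reducible representation of dimension $d$ lies in $\Phi'$, so $t\in\ker(\beta)$. Further,
$$\int_{G_d}tc_d^m=\frac1{q^d-1}\sum_{|O|=d}\ \sum_{\phi\in O}g(\phi)y(\phi)^m=\int_{\fq{d}^\times}g\,y^m.$$
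Now $\ord(gy^m)=M_{i-1}+d(m+1)-1$. By Corollary \ref{cor:cyclic} the integral is a unit for $m=r-1$ and lies in
$\mm$ for $m\geq r$. So, mod $\mm$, the matrix has units on its antidiagonal and zeros below it, and it is
invertible. The classes $tc_d^m$ with $m<r$ are thus linearly independent mod $\mm$. Since $\ker(\beta)$ has rank
$r$, Lemma \ref{lem:summand} completes the proof.
\end{proof}

\begin{prop}\label{prop:socle}
The classes $t$ and $c_d^s$ generate the same ideal of $R_d/\mm$.
\end{prop}
\begin{proof}
Let $A\subseteq L$ be generated over $E^0$ by the $x(\psi)$ for $\psi\in\Phi_d$. This is a complete local ring with
residue field $\Fp$, whose maximal ideal contains each $x(\psi)$. Write $\sim$ for equality up to a unit of $A$. The
formal group law gives $x(\phi)-x(\psi)\sim x(\phi\psi^{-1})$ and $x(\phi^j)\sim x(\phi)$ for $p\nmid j$.

Choose representatives $\psi_1,\ldots,\psi_s$ of the orbits in $\Phi'$ and put
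$$t'=N_d\Big(\prod_{l=1}^s(x-x(\psi_l))\Big)\in A\otimes_{E^0}R_d.$$
This reduces to $c_d^s$ in $R_d/\mm$, and vanishes on every reducible representation. As $\ker(\beta)$ is a
summand, $t'$ lies in $A\otimes_{E^0}\ker(\beta)$, so $t'=\lambda(c_d)t$ for some polynomial $\lambda$ over $A$. We
must show that $\lambda(0)$ is a unit. Fix an orbit $O$ of size $d$ and an element $\phi\in O$. Since $y(\phi)$ is in
the maximal ideal, it suffices to prove that $t'(V_O)\sim t(V_O)$.

By Proposition \ref{prop:t}, the functional $\alpha(a)\mapsto\int_{G_d}ta$ generates $\Hom_{E^0}(D^\Gamma,E^0)$ as a
$D^\Gamma$-module. So does the functional taking the coefficient of $y^{r-1}$, which by Lagrange interpolation is
$f\mapsto\sum_{h(\eta)=0}f(\eta)/h'(\eta)$. The two differ by a unit of $D^\Gamma$, and hence
$$t(V_O)\sim(q^d-1)/h'(y(\phi)).$$
Here the roots of $h$ are the values of $y$ on the $r$ orbits of size $d$.

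For $S\subseteq\Phi_d$ write $\langle S\rangle=\prod_{\psi\in S}x(\phi\psi^{-1})$. By Weierstrass preparation, a
series in $A[[x]]$ of Weierstrass degree $|S|$ which vanishes on $S$ is a unit multiple of
$\prod_{\psi\in S}(x-x(\psi))$. We use this three times.
\begin{itemize}
\item For $\psi$ in an orbit $O'$ of size $d$, the series $y-y(\psi)$ gives $y(\phi)-y(\psi)\sim\langle O'\rangle$.
Thus $h'(y(\phi))\sim\langle\Phi_d\setminus(\Phi'\cup O)\rangle$.
\item The coefficient of $x$ in $[q^d-1](x)$ gives $q^d-1\sim\langle\Phi_d\setminus\{\phi\}\rangle$.
\item For $0<j<d$, the series $[q^j-1](x)$ gives $x(\phi^{1-q^j})\sim\langle\Phi_j\rangle$.
\end{itemize}
Together these show that
$$t(V_O)\sim\langle\Phi'\rangle\,\langle O\setminus\{\phi\}\rangle\sim\langle\Phi'\rangle\prod_{0<j<d}\langle\Phi_j\rangle
=\prod_{O'\subseteq\Phi'}\langle O'\rangle^{d/|O'|}.$$
On the other hand,
$$t'(V_O)=\prod_{l=1}^s\prod_{j=0}^{d-1}\big(x(\phi^{q^j})-x(\psi_l)\big)
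\sim\prod_{l=1}^s\prod_{j=0}^{d-1}x\big(\phi\,\psi_l^{-q^{d-j}}\big)
=\prod_{O'\subseteq\Phi'}\langle O'\rangle^{d/|O'|},$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Classes in $R_d$ are determined by their values. With Lemma \ref{lem:onto} this gives the opening statement, part 1
and the first half of part 3. Lemma \ref{lem:e} provides $e\in\ker(\beta)$ with $e'=q^d-1-e\in\ker(\alpha)$. So
$q^d-1$ kills $R_d/(\ker(\alpha)+\ker(\beta))$, which is the cokernel in part 2. The product of the two kernels is
zero. Conversely, $ae=0$ forces $a\in\ker(\alpha)$ and $ae'=0$ forces $a\in\ker(\beta)$, which completes part 3.
Part 4 now follows from Proposition \ref{prop:t}.

By parts 1, 3 and 4, the ideal generated by $t$ in $K^0(BG_d)$ is isomorphic to $\Fp[y]/y^r$. Hence $tc_d^{r-1}$ is
a non-zero element of the socle, which is one-dimensional by duality. Part 5 follows from Proposition
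\ref{prop:socle}.
\end{proof}

\begin{rem}
Under the hypotheses of \cite{HMS} the ring $D^\Gamma$ is regular. This does not persist. For $p=2$, $q=3$ and
$d=2$, the $\Gamma$-norms of $[4](x)/[2](x)$ and $[8](x)/[4](x)$ are non-zero elements of $D^\Gamma$ whose product
is zero.
\end{rem}

\section{Fields of characteristic $p$}

From now on $q$ is a power of $p$. We will prove the following two results.

\begin{theorem}\label{thm:pgroup}
For every prime $p$ there is a finite $p$-group $U$ of nilpotency class two such that, for all $n\geq2$, the ring
$E^0(BU)$ has non-zero $p$-torsion and $K(n)^{\mathrm{odd}}(BU)\neq0$.
\end{theorem}

\begin{theorem}\label{thm:charp}
Let $p$ be any prime and $q$ any power of $p$.
\begin{enumerate}
\item There is an integer $\delta$, depending only on $p$, such that if $n\geq4$ and $d\geq\delta$ then
$E^0(BGL_d(\Fq))$ has non-zero $p$-torsion and $K(n)^{\mathrm{odd}}(BGL_d(\Fq))\neq0$.
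\item For no $n\geq1$ is $\bigoplus_dE^*(BGL_d(\Fq))$ a polynomial ring over $E^*$ under the transfer product.
\end{enumerate}
\end{theorem}

A torsion class restricts to zero on every even subgroup. So in the range of part 1 no family of abelian subgroups
gives jointly injective restriction maps, in contrast with Marsh's theorem.

The idea is to find a class in $H^3(BU;\Z)$ which vanishes on all abelian subgroups but is not killed by $Q_1$.
Classes with the first property make up the Bogomolov multiplier, which is known to be non-zero for suitable groups
of class two (\cite{Bogomolov}). The work lies in arranging the second property as well.

\subsection{A group of nilpotency class two}

Put $\ell=4p+2$, $k=\ell(\ell+1)$ and $m=2k+1$; we make no attempt to keep these small.

\begin{defn}
Let $J$ be the $\Fq$-vector space of tuples $(a,b,A,B,C)$, where $a,b\in\Fq$ and $A,B,C$ are matrices over $\Fq$ of
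sizes $m\times k$, $k\times m$ and $m\times m$. Give it the product
$$(a,b,A,B,C)(a',b',A',B',C')=(0,0,0,0,AB'-ab'I).$$
All triple products vanish, so $\Fq\oplus J$ is an associative algebra and $U=1+J$ is a $p$-group of class two.
Choose an additive map $\lambda:\Fq\to\Fp$ with $\lambda(1)=1$. The coordinates $a$ and $b$ are homomorphisms
$U\to\Fq$, so $(g,g')\mapsto\lambda(a(g)b(g'))$ is a cocycle. We write $\omega\in H^2(BU)$ for its class and
$\tilde\omega\in H^3(BU;\Z)$ for the integral Bockstein of $\omega$.
\end{defn}

\begin{lem}\label{lem:abelian}
The class $\tilde\omega$ restricts to zero on every abelian subgroup of $U$.
\end{lem}
\begin{proof}
If two elements of $U$ commute then their coordinates satisfy
$$AB'-A'B=(ab'-a'b)I.$$
The left-hand side has rank at most $2k<m$, so $ab'=a'b$. Our cocycle is therefore symmetric on any abelian subgroup
$U_0$. Regarded as a cocycle with values in $\Q/\Z$, it defines an abelian extension of $U_0$ by a divisible group,
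and this splits. So $\omega$ maps to zero in $H^2(BU_0;\Q/\Z)\simeq H^3(BU_0;\Z)$.
\end{proof}

\subsection{Cohomology in low degrees}

Our aim here is to show that $Q_1Q_0\omega\neq0$. Let $P\leqslant U$ be the subgroup of elements with all
coordinates in $\Fp$. Let $V$, $V'$ and $W$ be the $\Fp$-vector spaces of pairs $(a,b)$, pairs $(A,B)$ and matrices
$C$. Then $P$ is a central extension of $V\times V'$ by $W$ with cocycle $AB'-ab'I$. Thus $BP$ is the homotopy
pullback of maps
$$BV\longrightarrow K(W,2)\longleftarrow BV'$$
which pull the fundamental classes $\iota_{ij}$ back to $\delta_{ij}ab$ and $\sum_{l=1}^kA_{il}B_{lj}$ respectively.
Here coordinates are regarded as cohomology classes of degree one.

Let $H=H^*(K(W,2))$. By the calculations of Serre and Cartan (see \cite[Chapter 6]{McCleary}), this Hopf algebra is
the free graded-commutative algebra on the following primitive classes, where $\iota$ runs over the $\iota_{ij}$:
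\begin{itemize}
\item for $p=2$, the classes $\iota$ and $Sq^{2^{e-1}}\cdots Sq^2Sq^1\iota$ for $e\geq1$;
\item for $p$ odd, the classes $\iota$, $\xi_e=P^{p^{e-1}}\cdots P^1Q_0\iota$ for $e\geq0$, and $Q_0\xi_e$ for
$e\geq1$.
\end{itemize}
Put $\Hb=H$ if $p=2$, and let $\Hb$ be the quotient Hopf algebra $H/(\iota_{ij}^p)$ if $p$ is odd. Let
$Y_0=H^*(B(\Fp^m\times\Fp^m))$, with degree one classes $a_i$ and $b_j$. The map of spaces classifying the products
$a_ib_j$ induces an algebra map $\Hb\to Y_0$. Since $BV'\to K(W,2)$ is the sum of $k$ such maps, we have
$H^*(BV')=Y_0^{\otimes k}$, with $H$ acting through the coproduct of $\Hb$. The action on $H^*(BV)$ also factors
through $\Hb$.

\begin{lem}\label{lem:inj}
The map $\Hb\to Y_0^{\otimes\ell}$ given by the iterated coproduct is injective in degrees at most $\ell$.
\end{lem}
\begin{proof}
The primitives of $\Hb$ are spanned by the non-zero $p^f$-th powers of the generators, for $f\geq0$. For $p=2$
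their images in $Y_0$ are
$$(a_ib_j)^{2^f},\qquad(a_i^{2^e}b_j+a_ib_j^{2^e})^{2^f}\quad(e\geq1).$$
For $p$ odd, writing $\bar a=Q_0a$, they are
$$a_ib_j,\qquad\bar a_i^{p^e}b_j-a_i\bar b_j^{p^e}\quad(e\geq0),\qquad
(\bar a_i^{p^e}\bar b_j-\bar a_i\bar b_j^{p^e})^{p^f}\quad(e\geq1).$$
No monomial appears twice in either list, so $\Hb\to Y_0$ is injective on primitives.

Let $0\neq\xi\in\Hb$ be homogeneous, of positive degree at most $\ell$. Write $\xi^{[j]}$ for the component in
$(\Hb^{>0})^{\otimes j}$ of its iterated coproduct, and take $j$ maximal with $\xi^{[j]}\neq0$. Then
$1\leq j\leq\ell$. By maximality, the reduced coproduct in any factor kills $\xi^{[j]}$, so $\xi^{[j]}$ lies in the
$j^{\text{th}}$ tensor power of the primitives. Its image in $(Y_0^{>0})^{\otimes j}$ is therefore non-zero. This is
the component in $(Y_0^{>0})^{\otimes j}\otimes\Fp^{\otimes(\ell-j)}$ of the image of $\xi$.
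\end{proof}

\begin{lem}\label{lem:free}
There is a graded vector space $\Omega$, with $\Omega^0=\Fp$, and a map of $\Hb$-modules
$\Hb\otimes\Omega\to H^*(BV')$ which is an isomorphism in degrees at most $\ell$.
\end{lem}
\begin{proof}
Put $Y=Y_0^{\otimes\ell}$, so that $H^*(BV')=Y^{\otimes(\ell+1)}$. Let $Y_1$ be the image of $\Hb$ in $Y$, and let
$Y_2=Y/Y_1$, which lies in positive degrees. Then $Y^{\otimes(\ell+1)}$ has a filtration by $\Hb$-submodules with
quotients
$$Y_2^{\otimes j}\otimes Y_1\otimes Y^{\otimes(\ell-j)}\quad(0\leq j\leq\ell)\qquad\text{and}\qquad
Y_2^{\otimes(\ell+1)}.$$
The last of these vanishes in degrees at most $\ell$. In the others, Lemma \ref{lem:inj} allows us to replace $Y_1$
by $\Hb$ without changing those degrees. The result is a free module, as is any tensor product with a free module
over a Hopf algebra. By the bar complex, a map which is an isomorphism in degrees at most $\ell$ induces an
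isomorphism on $\Tor$ in internal degrees at most $\ell$. So $\Tor_1^{\Hb}(\Fp,H^*(BV'))$ vanishes in those degrees,
and a minimal free cover of $H^*(BV')$ has the required property.
\end{proof}

It is essential that the range in this lemma does not depend on $m$, since Lemma \ref{lem:abelian} needs $m>2k$.

\begin{prop}\label{prop:inflation}
The map $H^{2p+2}(BV)\to H^{2p+2}(BP)$ is injective. Hence $Q_1Q_0\omega\neq0$ in $H^{2p+2}(BU)$.
\end{prop}
\begin{proof}
As $K(W,2)$ is simply connected, there is an Eilenberg-Moore spectral sequence (\cite[Chapter 7]{McCleary})
$$E_2^{-j,t}=\Tor^H_{j,t}(H^*(BV),H^*(BV'))\Longrightarrow H^{t-j}(BP).$$
For $t\leq\ell$ we may replace $H^*(BV')$ by $\Hb\otimes\Omega$. In that range $E_2^{0,*}=H^*(BV)\otimes\Omega$,
which contains $H^*(BV)$. So it suffices to show that no differential hits $E^{0,2p+2}$. Such a differential starts
at $E^{-j,t}$ with $j\geq2$ and $t=2p+1+j$, and we check that $E_2^{-j,t}=0$.

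If $t>\ell$ then $j>2p+1$, so $t<2j$. The augmentation ideal of $H$ begins in degree $2$, so the bar complex is zero
in this bidegree. If $t\leq\ell$ and $p=2$ then the group vanishes because $\Hb\otimes\Omega$ is free over $H$. If
$t\leq\ell$ and $p$ is odd, resolve $\Hb$ over $H$ by the Koszul complex on the $\iota_{ij}^p$. Its
$j^{\text{th}}$ term begins in degree $2pj$, and $2pj>2p+1+j$. This proves the first claim.

Finally, up to sign, $\omega$ restricts on $P$ to the image of $ab$, and
$Q_1Q_0(ab)=\pm(\bar a^p\bar b-\bar a\bar b^p)$ is non-zero in $H^{2p+2}(BV)$. This includes $p=2$, where
$\bar a=a^2$ and $\bar b=b^2$.
\end{proof}

\subsection{A torsion class}

\begin{prop}\label{prop:torsion}
Let $\mathcal{E}$ be a $2$-periodic, Landweber exact, $BP$-oriented ring theory with $\mathcal{E}^*/(p,v_1)\neq0$.
Then $\mathcal{E}^0(BU)$ has non-zero $p$-torsion.
\end{prop}
\begin{proof}
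There is a class $\eta\in BP^{2p+2}(K(\Z,3))$ whose image in mod $p$ cohomology is $Q_1\iota_3$ (\cite{Tamanoi}).
Indeed, the boundary map $H^3(-;\Z_{(p)})\to BP\langle1\rangle^{2p+2}(-)$ reduces to a unit multiple of $Q_1$, and
by Wilson's splitting theorem (\cite{Wilson}) the map $BP^j\to BP\langle1\rangle^j$ is surjective on spaces for
$j\leq2p+2$.

Let $z\in BP^{2p+2}(BU)$ be the pullback of $\eta$ along $\tilde\omega:BU\to K(\Z,3)$. By Lemma \ref{lem:abelian},
$z$ restricts to zero on every abelian subgroup. By Proposition \ref{prop:HKR}, its image in
$\mathcal{E}^{2p+2}(BU)\simeq\mathcal{E}^0(BU)$ is killed by a power of $p$. It remains to see that this image is
not zero.

Let $X$ be a finite $(2p+2)$-skeleton of $BU$. The reduction of $z$ is $Q_1Q_0\omega$, which is non-zero in
$H^{2p+2}(X)$ by Proposition \ref{prop:inflation}. The theory $P(2)=BP/(p,v_1)$ takes values in modules over
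$P(2)^*=\Fp[v_2,v_3,\ldots]$ (\cite{JW}). Its Atiyah-Hirzebruch differentials have length at least
$2p^2-1>\dim X$. So $P(2)^*(X)$ is free over $P(2)^*$ on any lifts of a basis of $H^*(X)$, and we may take the image
of $z$ as one of these. As $\mathcal{E}^*/(p,v_1)\neq0$, the element $1\otimes z$ is non-zero in
$\mathcal{E}^*\otimes_{BP^*}P(2)^*(X)$. It is therefore non-zero in
$\mathcal{E}^*\otimes_{BP^*}BP^*(X)=\mathcal{E}^*(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pgroup}]
For $n\geq2$, Proposition \ref{prop:torsion} applies with $\mathcal{E}=E$. So $E^*(BU)$ is not free, and $U$ is not
even by Proposition \ref{prop:even}.
\end{proof}

\begin{rem}
For $q=p$ there is a more concrete choice of $z$. The proof of Lemma \ref{lem:abelian} shows that every abelian
subgroup of $U=P$ has cyclic image in $V$. We may then take the product of the Euler classes of $p+1$ non-trivial
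characters of $V$ with distinct kernels. This vanishes on abelian subgroups, and reduces to a unit multiple of
$\bar a^p\bar b-\bar a\bar b^p$.
\end{rem}

\subsection{Centralisers in the general linear groups}

We pass from $U$ to $GL_d(\Fq)$ by the principle, due to Barthel and Stapleton (\cite{BS}), that good behaviour of
$E$-theory is inherited by centralisers at lower heights. The next lemma is a form of the classical fact that the
classification of pairs of commuting matrices is wild (\cite{GP}).

\begin{lem}\label{lem:wild}
Let $\Lambda$ be an associative unital $\Fq$-algebra of dimension $e\geq2$, and let $d\geq e^2(e+3)/2$. Then $G_d$
contains two commuting unipotent elements whose common centraliser has $\Lambda^\times$ as a retract.
\end{lem}
\begin{proof}
Let $S=\Fq[X,Y]/(X,Y)^{e+1}$. Choose a basis $a_1,\ldots,a_e$ of $\Lambda$ and put $a_0=1$. The subspace
$$Z=\Big\{\sum_{j=0}^eX^jY^{e-j}\otimes aa_j\ \Big|\ a\in\Lambda\Big\}$$
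lies in the top degree of the free $S$-module $S\otimes\Lambda$, and so is a submodule. The quotient
$M'=(S\otimes\Lambda)/Z$ has dimension $e^2(e+3)/2$. Let $M=M'\oplus M''$ have dimension $d$, where $X$ and $Y$ act
as zero on $M''$. The centraliser of $1+X$ and $1+Y$ in $GL(M)$ is $\Aut_S(M)$.

Since $e\geq2$ we have $\soc(M')\subseteq(X,Y)M'$, and so $M/((X,Y)M+\soc(M))=\Lambda$. This gives a ring map
$\pi:\End_S(M)\to\End_{\Fq}(\Lambda)$. Given $f\in\End_S(M)$, lift its component $M'\to M'$ to an endomorphism of
$S\otimes\Lambda$. The lift preserves $Z$ and acts as $1\otimes\pi(f)$ in the top degree. Applying it to the element
of $Z$ with $a=1$ shows that $\pi(f)(a_j)=\pi(f)(1)a_j$ for all $j$. Thus $\pi(f)$ is a left multiplication, and
$\pi$ induces a homomorphism $\Aut_S(M)\to\Lambda^\times$. A section is given by letting $\Lambda^\times$ act by
left multiplication on $M'$ and trivially on $M''$.
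\end{proof}

For $n>2$, the theory $\mathcal{E}=L_{K(2)}E$ has $\mathcal{E}^0=E^0[u_2^{-1}]^\wedge_{(p,u_1)}$. This ring is flat
over $E^0$ and is non-zero mod $(p,u_1)$, so Proposition \ref{prop:torsion} applies. The following is a case of the
main theorem of \cite{Stapleton}; for faithful flatness see \cite[Proposition 2.7]{SS}.

\begin{prop}[Stapleton]\label{prop:stapleton}
Let $n>2$ and $\mathcal{E}=L_{K(2)}E$. There is a faithfully flat $\mathcal{E}^0$-algebra $C$, flat over $E^0$, such
that for every finite group $G$
$$C\otimes_{E^0}E^0(BG)\simeq\prod_\rho C\otimes_{\mathcal{E}^0}\mathcal{E}^0(BZ_G(\rho)),$$
where $\rho$ runs over the conjugacy classes of homomorphisms $\Z_p^{n-2}\to G$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:charp}]
For part 1, take $\Lambda=\Fq\oplus J$, so that $\Lambda^\times=\Fq^\times\times U$. Its dimension $e=3+2km+m^2$
depends only on $p$, and we put $\delta=e^2(e+3)/2$. Let $d\geq\delta$ and $n\geq4$. Unipotent elements of $G_d$
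have $p$-power order, so Lemma \ref{lem:wild} gives a homomorphism $\rho:\Z_p^{n-2}\to G_d$ whose centraliser has
$U$ as a retract. By Proposition \ref{prop:torsion}, multiplication by $p$ is not injective on
$\mathcal{E}^0(BZ_{G_d}(\rho))$. By faithful flatness and Proposition \ref{prop:stapleton}, it is not injective on
$C\otimes_{E^0}E^0(BG_d)$. As $C$ is flat over $E^0$, it is not injective on $E^0(BG_d)$. Proposition
\ref{prop:even} now shows that $G_d$ is not even.

For part 2, suppose that the ring is polynomial. Each $E^*(BG_d)$ is then free, and so lies in even degrees by
Proposition \ref{prop:HKR}. Hence each $G_d$ is even, and $R/\mm R=\bigoplus_dK^0(BG_d)$ is a domain. In particular,
the transfer product with $1\in K^0(BG_1)=\Fp$ is an injective map $K^0(BG_d)\to K^0(BG_{d+1})$. By Proposition
\ref{prop:duality} its transpose is $(q-1)^{-1}$ times the restriction map $K^0(BG_{d+1})\to K^0(BG_d)$, which is
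therefore surjective. By the Milnor sequence, $K^0(BGL_\infty(\Fq))$ surjects onto $K^0(BG_2)$, which has dimension
$|\Rep(G_2)|>1$. But Quillen (\cite{Quillen}) showed that $BGL_\infty(\Fq)$ has the mod $p$ homology of a point, so
$K^0(BGL_\infty(\Fq))=\Fp$. This contradiction completes the proof.
\end{proof}

\end{document}
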